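\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\title{Harmonic measure and universal spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Harmonic measure, dimension spectrum, interpolation, lemniscates,
Julia sets}
\subjclass{30C85, 30C55, 37F35}

\newcommand{\D}{\mathbb D}
\newcommand{\C}{\mathbb C}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Phisc}{\Phi_{\mathrm{sc}}}

\newtheorem{theorem}{Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem{lemma}{Lemma}

\begin{document}
\begin{abstract}
We compare harmonic measure on arbitrary plane domains with harmonic measure
on simply connected ones. We prove (I) the conjecture of Binder, Makarov, and
Smirnov that the two classes have the same universal dimension spectrum for
$\alpha\ge1$, and (II) a corresponding bound at each individual scale, with no
loss in the exponent. The proof treats disks of large harmonic measure as an
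interpolating sequence for a weighted space of polynomials, and then passes to
an extremal polynomial whose lemniscate is connected.
\end{abstract}
\maketitle

\section{Introduction}

We prove two theorems to the effect that no plane domain spreads out its
harmonic measure more efficiently than simply connected domains do. The first
confirms a conjecture of Binder, Makarov, and Smirnov \cite{BMS}. The second
is an inequality for a single scale, in which only a constant factor is lost.

Let $\Omega$ be a domain on the Riemann sphere with nonpolar boundary, and let
$\omega$ be its harmonic measure. After a M\"obius transformation we may, and
always will, assume that the pole is at $\infty$. Write $D(z,r)$ for the open
Euclidean disk with center $z$ and radius $r$, and set $\D=D(0,1)$. We put
\[
\alpha_\omega(z)=\liminf_{r\to0}\frac{\log\omega(D(z,r))}{\log r},
\qquad
E_\omega(\alpha)=\{z\in\partial\Omega:\ \alpha_\omega(z)\le\alpha\}.
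\]
The \emph{universal dimension spectrum} is the function
\[
\Phi(\alpha)=\sup_\Omega\ \dim E_\omega(\alpha),
\]
where $\dim$ is Hausdorff dimension. The same supremum over simply connected
domains is denoted by $\Phisc(\alpha)$. Vitali's covering lemma gives
$\Phi(\alpha)\le\alpha$. For small $\alpha$ the two spectra differ, because
Beurling's estimate makes $E_\omega(\alpha)$ empty when $\Omega$ is simply
connected and $\alpha<1/2$. Our two questions concern the range $\alpha\ge1$:
\begin{itemize}
\item[(I)] Is $\Phi(\alpha)=\Phisc(\alpha)$?
\item[(II)] Does the simply connected bound hold at every scale, up to a
constant? For instance, let $\Omega$ be a ``champagne domain'', whose
complement consists of well separated disks (``bubbles'') of diameter $r$ in
$\D$. Are there at most $Cr^{-\Phisc(\alpha)}$ bubbles of harmonic measure
about $r^\alpha$?
\end{itemize}
Theorems~\ref{spectrum} and~\ref{count} below answer both in the affirmative.

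A positive answer to (I) was conjectured in \cite{BMS}. Its interest is that
$\Phisc$ can be studied by conformal mapping: Makarov \cite{Makarov99}
expressed it in terms of integral means of derivatives of univalent functions.
For general domains, already the fact that $\omega$ lives on a set of
dimension at most one is a theorem of Jones and Wolff \cite{JW}. In
\cite{BMS} the conjecture was established in the setting of polynomial Julia
sets. Binder and Jones then announced an approximation theorem reducing the
general case to that setting (see \cite{BS}); to our knowledge, its proof has
not appeared. We use neither of these results. Problem (II) asks for more than
an identity between exponents, which cannot detect a factor $r^{-o(1)}$.

Our method starts from a paper of Ortega-Cerd\`a and Seip \cite{OS}. They
showed that harmonic measure on champagne subdomains of the disk determines
the densities that govern interpolation in Bergman spaces. The bridge between
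the two is built in \cite[Section 4]{OS}, following \cite{BO}: one smooths a
logarithmic potential by convolution, compares two Laplacians, and converts
the surplus into an analytic function with prescribed zeros and controlled
size. We cross this bridge with the Green function as the weight. The
Laplacian of the weight is then harmonic measure itself, and bubbles of
harmonic measure $\delta$ are sparse enough for interpolation by polynomials
of degree $10/\delta$. This replaces the domain by a polynomial. A variation
of critical values, of the kind used by Eremenko and Hayman \cite{EH} for the
length of lemniscates, then makes the lemniscate connected. The maximum
principle in a space of polynomials is also the main idea of \cite{BMS}.

Throughout, $X\lesssim Y$ means that $X/Y$ is bounded above by a constant, and
$X\simeq Y$ that it is bounded above and below by positive constants. Area
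measure is denoted by $m$. The letter $u$ is reserved for the Green function
of $\Omega$ with pole at $\infty$, extended by zero and regularized so as to
be subharmonic in $\C$. Thus $u\ge0$, $\Delta u=2\pi\omega$,
$u(z)=\log|z|+O(1)$ at infinity, and $u=0$ on $\partial\Omega$ outside a polar
set.

\section{Dimension spectra and integral means}

Let $\Sigma$ be the class of univalent functions $f(w)=w+b_0+O(1/w)$ in
$\{|w|>1\}$, and set
\[
I_f(t,R)=\int_0^{2\pi}|f'(Re^{i\theta})|^t\,d\theta,
\qquad
B(t)=\sup_{f\in\Sigma}\ \limsup_{R\to1}
\frac{\log I_f(t,R)}{\log\frac1{R-1}}.
\]
The \emph{universal integral means spectrum} $B$ is finite and convex on the
real line, hence continuous. For $t\ge0$ we have $\max(0,t-1)\le B(t)\le t$;
the bound $t-1$ comes from domains with a corner of small opening. We write
\[
\Pi(t)=B(t)+1-t,
\]
so that $0\le\Pi(t)\le1$ and $t+\Pi(t)\ge1$ for $t\ge0$.

\begin{theorem}\label{spectrum}
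For every $\alpha\ge1$,
\[
\Phi(\alpha)=\Phisc(\alpha)=\min_{0\le t\le2}\bigl(t+\alpha\Pi(t)\bigr).
\]
The supremum defining $\Phi(\alpha)$ is unchanged if it is restricted to
basins of infinity of hyperbolic polynomials whose Julia sets are Jordan
curves.
\end{theorem}

The second equality is Makarov's formula; it will be reproved along the way.
Every estimate for $B$ on $[0,2]$ now applies to all plane domains. For
example, by \cite[Theorem 8.5]{Pom92},
\[
B(t)\le t-\tfrac12+\bigl(4t^2-t+\tfrac14\bigr)^{1/2}\le4t^2,\qquad t\ge0,
\]
and the choice $t=(\alpha-1)/(8\alpha)$ yields
\begin{equation}\label{quadratic}
\Phi(\alpha)\le\alpha-\frac{(\alpha-1)^2}{16\alpha},\qquad\alpha\ge1.
\end{equation}
This is a quantitative form of the Jones--Wolff theorem. Indeed, if $\alpha$
is the $\omega$-essential supremum of $\alpha_\omega$, then
$\dim E_\omega(\alpha)\ge\alpha$, and \eqref{quadratic} rules out $\alpha>1$.

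Here is the statement for a single scale.

\begin{theorem}\label{count}
Let $0<r\le1/2$, $\delta>0$, and $L\ge1$. Let $\Lambda\subset D(0,1/2)$ be a
set of $N$ points at mutual distances at least $4r$, and suppose that
\begin{equation}\label{good}
\omega(D(\lambda,r))\ge\delta
\quad\text{and}\quad
\sup_{D(\lambda,5r)}u\le L\delta
\qquad\text{for all }\lambda\in\Lambda.
\end{equation}
Then, with a constant $C$ that depends only on $L$,
\begin{equation}\label{countt}
N\le Cr^{-t}\delta^{-\Pi(t)},\qquad 0\le t\le2.
\end{equation}
In particular, $N\le Cr^{-\Phisc(\alpha)}$ if $\delta=r^\alpha$ and
$\alpha\ge1$.
\end{theorem}

To verify the condition on $u$, one may use Jensen's formula together with the
Poisson majorization of $u$ in $D(z,10r)$. They give
\begin{equation}\label{jensen}
\sup_{D(z,5r)}u\le3\int_0^{10r}\omega(D(z,s))\,\frac{ds}s
\qquad\text{whenever }u(z)=0.
\end{equation}
Consider bubbles of diameter $r$ whose centers lie in $D(0,1/2)$ at mutual
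distances at least $20r$. By \eqref{jensen}, those with harmonic measure in
$[\delta,2\delta]$ satisfy \eqref{good} with $L=18$, and (II) is answered.
Moreover, by \eqref{quadratic}, the bubbles with harmonic measure in
$[re^{-s},2re^{-s}]$, $s\ge0$, carry a total mass of at most
\[
C\exp\left(-\frac{s^2}{16(s+\log(1/r))}\right),
\]
with $C$ absolute. This Gaussian bound takes effect when $s$ is of order
$\sqrt{\log(1/r)}$, a range that the spectra do not see.

The condition on $u$ cannot be dropped: about $r^{-2}$ equal bubbles share the
harmonic measure almost evenly if their radii are small enough, whereas
$\Phisc(2)<2$. In the same vein, the packing dimension of harmonic measure in
the plane can equal $2$ \cite{GM}.

We close this section with the classical estimates that we need (see
\cite{Pom75}). Let $f\in\Sigma$ map onto $\Omega$, and let
$K=\C\setminus\Omega$. Then $u(f(w))=\log|w|$,
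$K\subset\overline{D(b_0,2)}$, $|f(w)-b_0|\le2|w|$, and
\begin{gather}
1-|w|^{-2}\le|f'(w)|\le(1-|w|^{-2})^{-1},\label{lowner}\\
\tfrac14(|w|-1)|f'(w)|\le\dist(f(w),K)\le2(|w|^2-1)|f'(w)|.\label{koebe}
\end{gather}
(For the last inequality, apply Koebe's estimate to $1/(f(1/\zeta)-a)$, where
$a$ is a point of $K$ farthest from $f(w)$.) A change of variables now shows
that
\begin{equation}\label{area}
\int_{0<u<3}u^q\dist(z,K)^{t-2}\,dm(z)
\simeq\int_1^{e^3}I_f(t,R)\,(R-1)^{q+t-2}\,dR,
\end{equation}
with constants depending only on $t$ and $q$. It is convenient to work at
first with the uniform exponents
\[
B^*(t)=\limsup_{R\to1}\ \sup_{f\in\Sigma}
\frac{\log I_f(t,R)}{\log\frac1{R-1}},
\qquad
\Pi^*(t)=B^*(t)+1-t.
\]
Clearly $\Pi^*\ge\Pi$. Equality on $[0,2]$ will be obtained in
Section~\ref{julia}.

\section{Polynomials vanishing on $\Lambda$}

By a \emph{branch} of a polynomial $Q$ we mean an analytic function $\varphi$
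on $\D$ with $Q(\varphi(w))=w$. A branch is univalent, and distinct branches
have disjoint images. We will attach branches to the points of $\Lambda$ by
means of H\"ormander's estimate, in the following form.

\begin{theoremA}
Let $\psi$ be subharmonic in $\C$, with $\Delta\psi\ge c>0$ on an open set
$U$. Let $g$ be smooth with compact support in $U$. Then there is a solution
$h$ of $\partial h/\partial\bar z=g$ in $\C$ such that
\[
\int_\C|h|^2e^{-2\psi}\,dm\le\frac4c\int_\C|g|^2e^{-2\psi}\,dm.
\]
\end{theoremA}

This follows from \cite[Lemma 4.4.1]{Hormander}: mollify $\psi$, add
$\varepsilon|z|^2$, and take a weak limit of the solutions as these smooth
weights decrease to $\psi$.

\begin{lemma}\label{interpolation}
Under the hypotheses of Theorem~\ref{count}, with $N\ge1$, there is a monic
polynomial $Q$ of degree $d$, $2\le d\le10/\delta$, that has at least $N/2$
branches $\varphi$ with
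\[
|\varphi'(0)|\gtrsim e^{-18L}r.
\]
The implied constant is absolute.
\end{lemma}

\begin{proof}
Let $U$ be the union of the disjoint disks $D(\lambda,2r)$, and let $u_r(z)$
be the mean of $u$ over $D(z,3r)$. Then $u_r$ is continuous, nonnegative, and
subharmonic. By \eqref{good},
\[
u_r(z)\le L\delta,\qquad
\Delta u_r(z)=\frac{2\,\omega(D(z,3r))}{9r^2}\ge\frac{2\delta}{9r^2},
\qquad z\in U.
\]
Define $\sigma(z)=0$ for $|z|\ge2r$ and
\[
\sigma(z)=\log\frac{|z|}{2r}+\frac12\Bigl(1-\frac{|z|^2}{4r^2}\Bigr),
\qquad|z|<2r.
\]
Then $\sigma\le0$, and $\Delta\sigma$ consists of a mass $2\pi$ at the origin
and the density $-1/(2r^2)$ on $D(0,2r)$. Hence
\[
\psi(z)=\frac9\delta\,u_r(z)+2\sum_{\lambda\in\Lambda}\sigma(z-\lambda)
\]
is subharmonic in $\C$, and on $U$ it satisfies $\Delta\psi\ge r^{-2}$ and
$\psi\le9L$.

Fix a smooth function $\chi$ with compact support in $D(0,2)$ and equal to $1$
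on $\D$. Put
\[
X(z)=\sum_{\lambda\in\Lambda}
\chi\Bigl(\frac{z-\lambda}r\Bigr)\frac{z-\lambda}r,
\qquad g=\frac{\partial X}{\partial\bar z}.
\]
The function $g$ lives on the annuli $r\le|z-\lambda|<2r$, where
$|g|\lesssim1/r$ and $e^{-2\psi}\le16$. Theorem~A provides $h$ such that
$P=X-h$ is entire and
\begin{equation}\label{l2}
\int_\C|h|^2e^{-2\psi}\,dm\lesssim Nr^2.
\end{equation}
Since $\psi=(9/\delta)\log|z|+O(1)$ at infinity, $P$ is a polynomial of degree
less than $9/\delta$. In $D(\lambda,r)$ the function $h$ is analytic, and it
vanishes at least to second order at $\lambda$ because $e^{-2\psi}$ has the
singularity $|z-\lambda|^{-4}$.

From \eqref{l2} and $\psi\le9L$ we get
$\sum_\lambda\int_{D(\lambda,r)}|h|^2\,dm\lesssim e^{18L}Nr^2$. By the
inequality of Chebyshev and the mean value property, at least half of the
points $\lambda$ satisfy $|h|\le M$ on $D(\lambda,r/2)$, where $M\ge1$ is an
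absolute multiple of $e^{9L}$. For these points, Schwarz's lemma gives
\[
|h(z)|\le4M|z-\lambda|^2/r^2,\qquad z\in D(\lambda,r/2).
\]

Set $\eta=1/(8M)$, $d=\lceil9/\delta\rceil$, and $Q(z)=z^d+6P(z)/\eta$. Then
$Q$ is monic, and $9\le d\le10/\delta$ since $\delta\le1$. Let $\lambda$ be
one of the selected points and note that $D(\lambda,r)\subset\D$. If $w\in\D$
and $|z-\lambda|=\eta r$, then $|h(z)|\le\eta/2$, so that
\[
\Bigl|Q(z)-w-\frac{6(z-\lambda)}{\eta r}\Bigr|
\le|z|^d+|w|+\frac{6|h(z)|}\eta\le5<6.
\]
By Rouch\'e's theorem, $Q-w$ has exactly one zero $\varphi(w)$ in
$D(\lambda,\eta r)$, and this defines a branch. Finally, $|Q|\lesssim M^2$ on
$D(\lambda,r/2)$, and so $|Q'|\lesssim M^2/r$ on $D(\lambda,\eta r)$. Therefore
$|\varphi'(0)|\gtrsim r/M^2$.
\end{proof}

\section{Connected lemniscates}

Lemma~\ref{interpolation} leaves us with a problem about polynomials. For
$t>0$ and $d\ge2$, set
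\[
S_t(Q)=\sum_\varphi|\varphi'(0)|^t,\qquad A_d(t)=\sup_Q S_t(Q).
\]
The sum is over all branches of $Q$, and the supremum is over all monic
polynomials of degree $d$. The example $z^d+1$ shows that $A_d(t)>0$. Since
$S_t$ is invariant under translations of $z$, it is enough to consider
\emph{centered} polynomials $Q(z)=z^d+O(z^{d-2})$.

\begin{lemma}\label{extremal}
The supremum $A_d(t)$ is attained by a centered polynomial all of whose
critical values lie in $\overline\D$.
\end{lemma}

\begin{proof}
We check first that extremal polynomials exist. Suppose the zero set of $Q$
has diameter $R>0$. Each point $z$ is at distance at least $R/2$ from some
zero. If $|Q(z)|<1$, then $z$ must be within $(2/R)^{1/(d-1)}$ of another
zero. So the area of $\{|Q|<1\}$ tends to zero as $R\to\infty$. This area is
at least $\pi|\varphi'(0)|^2$ for each of the at most $d$ branches. Hence
$S_t(Q)\to0$ as $Q$ tends to infinity among centered polynomials.

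Also, $S_t$ is upper semicontinuous. Indeed, if $Q_n\to Q$, the branches of
the $Q_n$ are uniformly bounded, and along a subsequence they converge to
branches of $Q$. Distinct branches have distinct limits, because a limit
$\varphi$ sends $0$ to a simple zero of $Q$, which attracts only one zero of
$Q_n$. Thus the centered extremal polynomials form a nonempty compact set.
Among them choose $Q$ for which the sum of the moduli of the critical values,
counted with multiplicity, is least.

Assume that $Q$ has a critical value $v$ with $|v|>1$. Take a smooth function
$\theta$ that equals $1$ near $v$ and whose compact support avoids
$\overline\D$ and the other critical values. For small $s\in\C$, the map
$\tau_s(w)=w+s\theta(w)$ is a quasiconformal diffeomorphism of $\C$. The
Beltrami coefficient of $\tau_s\circ Q$ has compact support, vanishes on
$\{|Q|<1\}$, and depends analytically on $s$. Let $h_s(z)=z+O(1/z)$ be the
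quasiconformal homeomorphism with this coefficient. By the Ahlfors--Bers
theorem \cite{AB}, $h_s(z)$ is continuous in $(s,z)$ and analytic in $s$. The
function
\[
Q_s=\tau_s\circ Q\circ h_s^{-1}
\]
is entire, and its behavior at infinity shows that it is a centered polynomial
of degree $d$. Its critical values, with their multiplicities, are those of
$Q$, except that $v$ has moved to $v+s$.

For each branch $\varphi$ of $Q$, the function $h_s\circ\varphi$ is a branch
of $Q_s$, and $(h_s\circ\varphi)'(0)$ is analytic in $s$. Consequently
\[
s\mapsto\sum_\varphi|(h_s\circ\varphi)'(0)|^t
\]
is subharmonic. It is at most $S_t(Q_s)\le A_d(t)$, and it equals $A_d(t)$ at
$s=0$. By the maximum principle it is constant, so every $Q_s$ is extremal.
Taking $s=-\varepsilon v$ with $\varepsilon>0$ small, we contradict the choice
of $Q$.
\end{proof}

We can now bring in conformal mapping.

\begin{lemma}\label{branches}
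For $0<t<2$ and $d\ge2$ we have $A_d(t)\le27^t\,d^{\,\Pi^*(t)}$.
\end{lemma}

\begin{proof}
Let $Q$ be given by Lemma~\ref{extremal} and put $K=\{|Q|\le1\}$. The
polynomial $Q$ is an unbranched covering of $\{|w|>1\}$ by the connected set
$\C\setminus K$. Hence $Q^{1/d}$ is conformal there, and its inverse $f$
belongs to $\Sigma$ and has $b_0=0$. In particular $K\subset\overline{D(0,2)}$.
The Green function of the complement of $K$ is $u=d^{-1}\log^+|Q|$.

Let $\varphi_j$ be the branches of $Q$, and write $z_j=\varphi_j(0)$ and
$r_j=|\varphi_j'(0)|\le2$. The disks $D(z_j,r_j/4)$ are disjoint by Koebe's
theorem. Since $|Q'(z_j)|=1/r_j$, Cauchy's estimate gives a point $\zeta_j$
with $|\zeta_j-z_j|=3r_j$ and $|Q(\zeta_j)|\ge3$. Thus $u(\zeta_j)\ge1/d$.

Fix $q>\Pi^*(t)$, so that $q>0$. In this paragraph the constants depend only
on $t$ and $q$. For every positive exponent $q$, the value $u(\zeta)^q$ of a
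continuous nonnegative subharmonic function is bounded by a constant times the
mean of $u^q$ over any disk centered at $\zeta$ (apply
\cite[Theorem 9.20]{GT} to mollifications of $u$). Therefore
\[
d^{-q}r_j^t\lesssim r_j^{t-2}\int_{D(z_j,4r_j)}u^q\,dm.
\]
If $z\notin K$ lies in $D(z_j,4r_j)$, then $r_j\ge\dist(z,K)/4$. By
disjointness, only boundedly many such $r_j$ belong to any one dyadic
interval. As $t<2$, it follows that
\[
\sum_{j:\ z\in D(z_j,4r_j)}r_j^{t-2}\lesssim\dist(z,K)^{t-2}.
\]
All the disks $D(z_j,4r_j)$ lie in $D(0,10)$, where $u\le\log12<3$. Summing
over $j$ and using \eqref{area}, we obtain
\begin{equation}\label{rough}
d^{-q}A_d(t)\lesssim\int_1^{e^3}I_f(t,R)\,(R-1)^{q+t-2}\,dR\lesssim1.
\end{equation}
The last bound is uniform in $f$, by \eqref{lowner} and because
$q+t-2-B^*(t)>-1$.

We remove the loss by iteration. The branches $\varphi_j/4$ of $F(z)=Q(4z)$
map $\D$ into $D(0,1/2)$. On that smaller disk, Koebe's distortion theorem
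gives $|\varphi_j'/4|\ge r_j/27$. Compositions of $k$ of these maps are
distinct branches of the iterate $F^{\circ k}$. The leading coefficient of
$F^{\circ k}$ exceeds $1$, so $F^{\circ k}(z/\kappa)$ is monic for some
$\kappa>1$, and this rescaling multiplies the branches by $\kappa$. By
\eqref{rough},
\[
\bigl(27^{-t}A_d(t)\bigr)^k\le A_{d^k}(t)\lesssim d^{kq}.
\]
Take $k$th roots, let $k\to\infty$, and then let $q$ decrease to $\Pi^*(t)$.
\end{proof}

\section{Julia sets of Faber polynomials}\label{julia}

This section supplies the simply connected examples. That a configuration
which is extremal at one scale can be repeated at all scales is the principle
of fractal approximation of Carleson and Jones \cite{CJ} and Makarov
\cite{Makarov99}. We carry it out with polynomials.

A \emph{system} consists of a polynomial $G$ of degree $d\ge2$, two disjoint
closed disks $W$ and $V$ with $W$ centered at $0$, and distinct analytic
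inverses $g_1,\dots,g_N$ of $G$, $N\ge1$, defined near $V$, such that
\begin{itemize}
\item[(i)] the interior of $W$ contains $G(W)$ and all critical values of $G$;
\item[(ii)] each $g_i$ maps $V$ into its interior, and for some constants
$0<a\le b<1$,
\[
a|z-z'|\le|g_i(z)-g_i(z')|\le b|z-z'|,\qquad z,z'\in V.
\]
\end{itemize}
The sets $g_i(V)$ are disjoint, whence $N\le d$ and $Na^2\le1$.

\begin{lemma}\label{system}
In any system, $G$ is hyperbolic and its Julia set is a Jordan curve. Harmonic
measure on its basin of infinity $\Omega$ satisfies
\begin{equation}\label{sysdim}
\dim E_\omega\Bigl(\frac{\log d}{\log(1/b)}\Bigr)\ge\frac{\log N}{\log(1/a)}.
\end{equation}
Moreover,
\begin{equation}\label{sysmeans}
Na^2b^{t-2}\le d^{\,\Pi(t)},\qquad0\le t\le2.
\end{equation}
\end{lemma}

\begin{proof}
By (i), the interior of $W$ contains the critical values of all iterates of
$G$. Its preimages under these iterates are therefore connected. They increase
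to the basin of the attracting fixed point in $W$, and this basin contains
every finite critical point. So $G$ is hyperbolic with exactly two Fatou
components, and its Julia set is a Jordan curve \cite[Section VI.2]{CG}.

The fixed point of $g_1$ is a repelling fixed point of $G$. Thus the interior
of $V$ meets $\partial\Omega$, and $\omega(V)>0$. Let $g$ be any of the $N^k$
compositions of $k$ maps $g_i$. From $u\circ G=d\,u$ we get
$u\circ g=d^{-k}u$ near $V$, and hence $\omega(g(V))=d^{-k}\omega(V)$. The
diameter of $g(V)$ is $\lesssim b^k$. It follows that
$\alpha_\omega\le\log d/\log(1/b)$ on the attractor of the maps $g_i$. Since
the sets $g_i(V)$ are disjoint, the lower bound in (ii) shows that this
attractor has dimension at least $\log N/\log(1/a)$
\cite[Proposition 9.7]{Falconer}. This proves \eqref{sysdim}.

Next choose a closed disk $U\subset V\cap\Omega$ so small that
$\max_Uu<d\min_Uu$. The sets $g(U)$, for all compositions $g$ of all lengths
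$k$, are pairwise disjoint. The area of $g(U)$ is $\gtrsim a^{2k}$, and on
this set $u\simeq d^{-k}$ and $\dist(z,\partial\Omega)\lesssim b^k$. If $q$ is
defined by $d^q=Na^2b^{t-2}$, the left side of \eqref{area} is therefore
infinite. This is unaffected by the dilation that puts the Riemann map of
$\Omega$ in $\Sigma$. The right side of \eqref{area} is finite for $q>\Pi(t)$,
so $q\le\Pi(t)$.
\end{proof}

Associate with each system the triple
\[
\frac1{\log d}\Bigl(\log\frac1a,\ \log\frac1b,\ \log N\Bigr).
\]
Let $\mathcal S$ be the set of pairs $(x,y)$ for which $(x,x,y)$ is a limit of
such triples. It is closed, and $0\le y\le\min(1,2x)$ on $\mathcal S$.

\begin{lemma}\label{convex}
The set $\mathcal S$ is convex.
\end{lemma}

\begin{proof}
It suffices to show that the midpoint of the triples of two systems is a limit
of triples. Label the systems by $1$ and $2$, and let $c_i$ be the center of
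$V_i$. For a large integer $n$, the polynomial $T_{12}(z)=c_1(z/c_2)^n$ maps
$W_2$ into the interior of $W_1$, and its only critical value is $0$. Its
inverse $c_2(z/c_1)^{1/n}$ is a bi-Lipschitz map of $V_1$ into the interior of
$V_2$. Define $T_{21}$ symmetrically, and fix $n$. For large $k_1$ and $k_2$,
the polynomial
\[
G_1^{\circ k_1}\circ T_{12}\circ G_2^{\circ k_2}\circ T_{21}
\]
forms a system with the disks $W_1$ and $V_1$, and
\[
d=n^2d_1^{k_1}d_2^{k_2},\quad N=N_1^{k_1}N_2^{k_2},\quad
a\simeq a_1^{k_1}a_2^{k_2},\quad b\simeq b_1^{k_1}b_2^{k_2}.
\]
Now let $k_1,k_2\to\infty$ in such a way that
$k_1\log d_1/(k_2\log d_2)\to1$.
\end{proof}

\begin{lemma}\label{faber}
For each $t\ge0$ there is a point $(x,y)\in\mathcal S$ with
$y-tx\ge\Pi^*(t)$.
\end{lemma}

\begin{proof}
For a large integer $d$, put $R=d^{4/d}$. Then $\log(1/(R-1))/\log d\to1$.
Since $I_f(t,R)$ is nonincreasing in $R$, there are infinitely many $d$, and
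functions $f\in\Sigma$ depending on $d$, with
$I_f(t,R)\ge d^{B^*(t)-o(1)}$. We translate $f$ so that its omitted set $K$
contains $0$.

By averaging over the argument of $T$, we find $T$ with $|T|=d^4$ such that
the roots $w_1,\dots,w_d$ of $w^d=T$ satisfy
\[
\sum_{k=1}^d\rho_k^t\ge d^{\,\Pi^*(t)-o(1)},\qquad\rho_k=|f'(w_k)|/d.
\]
Put $z_k=f(w_k)$. As $R-1\ge(4\log d)/d$, we have by \eqref{lowner} and
\eqref{koebe}
\[
d^{-2}\le\rho_k\le\frac{|z_k|}{\log d},\qquad|z_k|\le6.
\]
The annulus $d^{-2}\le|z|\le6$ can be covered by $O(\log d)$ disks
$D(c,|c|/20)$ centered in it, and the $\rho_k$ fall into $O(\log d)$ dyadic
intervals. So there are $c$, $\rho$, and a set of $N$ indices $k$ for which
\begin{equation}\label{selected}
|z_k-c|\le\frac{|c|}{20},\qquad\rho\le\rho_k\le2\rho,\qquad
N\rho^t\ge d^{\,\Pi^*(t)-o(1)}.
\end{equation}

Let $F$ be the Faber polynomial of degree $d$, that is, the polynomial part of
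$(f^{-1})^d$ at infinity. For $z\in K$,
\[
F(z)=\frac1{2\pi i}\int_{|w|=1+1/d}\frac{w^df'(w)}{f(w)-z}\,dw,
\]
and \eqref{koebe} gives $|F|\le16d$ on $K$. The function $F(f(w))-w^d$
vanishes at infinity, so by the maximum principle
\begin{equation}\label{fabererror}
|F(f(w))-w^d|\le17d,\qquad|w|>1.
\end{equation}
Cauchy's estimate in the variable $w^d$, on a disk of radius $|w|^d/2$, shows
that $F'(f(w))\ne0$ when $|w|^d>34d$. Thus all critical values of $F$ have
modulus at most $51d$.

We claim that for large $d$ a system is obtained from
\[
G=cF/T,\qquad W=\overline{D(0,d^{-5/2})},\qquad V=\overline{D(c,|c|/10)}.
\]
The two disks are disjoint. If $|w|\ge1+1/d$, then $|f(w)|\gtrsim d^{-2}$ by
\eqref{lowner} and \eqref{koebe}, and so $f(w)\notin W$. Hence
$|F|\lesssim d$ on $W$. It follows that $G(W)$ and the critical values of $G$
lie within $O(d^{-3})$ of the origin, which gives (i).

For each selected index $k$, the function $\gamma_k(\zeta)=f(w_k\zeta^{1/d})$
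is univalent in $D(1,1/2)$, with $\gamma_k(1)=z_k$ and
$|\gamma_k'(1)|\simeq\rho$. These functions have disjoint images. By
\eqref{fabererror},
\[
G(\gamma_k(\zeta))/c=\zeta+O(d^{-3}),\qquad\zeta\in D(1,1/2).
\]
By Rouch\'e's theorem, the left side has an inverse
$e_k:D(1,1/5)\to D(1,1/4)$, and $e_k(\zeta)=\zeta+O(d^{-3})$. Then
$g_k(z)=\gamma_k(e_k(z/c))$ is an inverse of $G$ near $V$. Koebe's distortion
theorem gives
\[
|g_k(z)-z_k|\lesssim\rho,\qquad
|g_k(z)-g_k(z')|\simeq\frac\rho{|c|}\,|z-z'|,\qquad z,z'\in V.
\]
Since $\rho/|c|\lesssim1/\log d$, condition (ii) holds with
$a\simeq b\simeq\rho/|c|$. This proves the claim.

We have $a\gtrsim\rho\gtrsim d^{-2}$, so the triples of these systems are
bounded, and $Na^t\ge d^{\,\Pi^*(t)-o(1)}$ by \eqref{selected}. Any limit
point of the triples gives the required $(x,y)$.
\end{proof}

By \eqref{sysmeans}, every $(x,y)\in\mathcal S$ satisfies $y-tx\le\Pi(t)$ for
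$0\le t\le2$. Comparing with Lemma~\ref{faber}, we conclude that
\begin{equation}\label{uniform}
\Pi^*(t)=\Pi(t),\qquad0\le t\le2.
\end{equation}

\section{Proof of Theorems 1 and 2}

We start with \eqref{countt}. For $0<t<2$, Lemma~\ref{interpolation},
Lemma~\ref{branches}, and \eqref{uniform} give
\[
\frac N2\bigl(ce^{-18L}r\bigr)^t\le A_d(t)\le27^t(10/\delta)^{\Pi(t)},
\]
where $c>0$ is absolute. Since $\Pi(t)\le1$, this is \eqref{countt} with $C$
an absolute multiple of $e^{36L}$. The cases $t=0$ and $t=2$ follow by
continuity. The last assertion of Theorem~\ref{count} is obtained by
minimizing over $t$, once Theorem~\ref{spectrum} is known.

To prove Theorem~\ref{spectrum}, set
\[
\Psi(\alpha)=\min_{0\le t\le2}\bigl(t+\alpha\Pi(t)\bigr).
\]
This function is continuous and nondecreasing, and $\Psi(1)=1$. Let
$\Phi_J(\alpha)$ be the supremum of $\dim E_\omega(\alpha)$ over the basins of
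infinity described in the theorem. Since $\Phi_J\le\Phisc\le\Phi$, we need to
show that $\Phi(\alpha)\le\Psi(\alpha)\le\Phi_J(\alpha)$ for $\alpha\ge1$.

We first show that $\Phi(\alpha)\le\Psi(\alpha)$. By scaling, assume that
$\partial\Omega\subset D(0,1/2)$. The set $E_\omega(1)$ has dimension at most
$1\le\Psi(\alpha)$, and polar sets have dimension zero. It is therefore enough
to consider points $z\in\partial\Omega$ with $u(z)=0$ and
$1<\alpha_\omega(z)\le\alpha$. Fix $\gamma>\alpha$. We claim that at every such
point there are arbitrarily small $r=2^{-k}$ with
\begin{equation}\label{scale}
\omega(D(z,r))\ge r^\gamma,\qquad
\sup_{D(z,5r)}u\le L\,\omega(D(z,r)),
\end{equation}
where $L\ge1$ depends only on $\gamma$.

To see this, write $\omega_j=\omega(D(z,2^{-j}))$ for $j\in\mathbb Z$. There
are arbitrarily large $n$ with $\omega_n\ge2^{-\gamma n}$. For such an $n$, put
\[
p_j=\min\bigl(2^{(j-n)/2},\ 2^{2\gamma(j-n)}\bigr).
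\]
Because $\alpha_\omega(z)>1$ and $\omega_j\le1$, the products $\omega_jp_j$
tend to $0$ as $j\to\pm\infty$. Let $k$ be an index at which they are largest.
Then $\omega_kp_k\ge\omega_n\ge2^{-\gamma n}$. Since
$p_k\le2^{\gamma(k-n)}$, this gives $\omega_k\ge2^{-\gamma k}$. Since
$\omega_kp_k\le2^{2\gamma(k-n)}$, it also gives $k\ge n/2$. Finally,
$2^{1/2}\le p_{j+1}/p_j\le2^{2\gamma}$, and so
\[
\omega_{k+j}\le2^{-j/2}\omega_k,\qquad
\omega_{k-j}\le2^{2\gamma j}\omega_k,\qquad j\ge0.
\]
Inserting these bounds in \eqref{jensen}, we obtain \eqref{scale}.

Let $E_k$ be the set of $z\in\partial\Omega$ that satisfy \eqref{scale} with
$r=2^{-k}$, $k\ge1$. Divide it into $O(k)$ classes according to the dyadic
number $\delta\ge r^\gamma/2$ for which $\delta\le\omega(D(z,r))<2\delta$. In
each class choose a maximal $4r$-separated set. It satisfies \eqref{good} with
$2L$ in place of $L$, so \eqref{countt} applies. Minimizing over $t$, we find
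that $E_k$ is covered by $O(k\,2^{k\Psi(\gamma)})$ disks of radius
$4\cdot2^{-k}$. Hence the set of points that belong to infinitely many $E_k$
has dimension at most $\Psi(\gamma)$. Letting $\gamma$ decrease to $\alpha$,
we get $\dim E_\omega(\alpha)\le\Psi(\alpha)$.

It remains to show that $\Psi(\alpha)\le\Phi_J(\alpha)$. For $\alpha=1$ the
polynomial $z^2$ suffices, so let $\alpha>1$. The set $\mathcal S$ contains
$(0,0)$: Lemma~\ref{faber} with $t=3$ gives a point with $3x\le y\le2x$ and
$x\ge0$. It also contains $(1,1)$, as is seen for large $d$ from $G(z)=z^d$,
$W=\overline{D(0,1/2)}$, $V=\overline{D(1,1/4)}$, and the inverses
$e^{2\pi ik/d}z^{1/d}$ with $0\le k\le d/100$. By Lemma~\ref{convex},
\[
Y(x)=\max\{y:\ (x,y)\in\mathcal S\}
\]
is a concave function on an interval that contains $[0,1]$.

Fix $x$ with $1/\alpha<x<1$, and let $t$ be the slope of a supporting line of
$Y$ at $x$. Thus
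\[
y'-tx'\le Y(x)-tx\qquad\text{for all }(x',y')\in\mathcal S.
\]
Testing with $(1,1)$ and using $Y(x)\le1$, we get $t\ge0$. Testing with
$(0,0)$ and using $Y(x)\le2x$, we get $t\le2$. Testing with the point from
Lemma~\ref{faber}, we get $Y(x)\ge tx+\Pi(t)$. Now apply \eqref{sysdim} to
systems whose triples converge to $(x,x,Y(x))$. Since $1/x<\alpha$, the result
is
\[
\Phi_J(\alpha)\ge\frac{Y(x)}x\ge t+\frac{\Pi(t)}x\ge\Psi(1/x).
\]
Letting $x$ decrease to $1/\alpha$ completes the proof of both theorems.

\begin{thebibliography}{99}

\bibitem{AB}
L. Ahlfors and L. Bers, \emph{Riemann's mapping theorem for variable metrics},
Ann. of Math. (2) \textbf{72} (1960), 385--404.

\bibitem{BS}
D. Beliaev and S. Smirnov, \emph{Harmonic measure on fractal sets}, European
Congress of Mathematics (Stockholm, 2004), Eur. Math. Soc., Z\"urich, 2005,
41--59.

\bibitem{BO}
B. Berndtsson and J. Ortega-Cerd\`a, \emph{On interpolation and sampling in
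Hilbert spaces of analytic functions}, J. Reine Angew. Math. \textbf{464}
(1995), 109--128.

\bibitem{BMS}
I. Binder, N. Makarov, and S. Smirnov, \emph{Harmonic measure and polynomial
Julia sets}, Duke Math. J. \textbf{117} (2003), 343--365.

\bibitem{CG}
L. Carleson and T. W. Gamelin, \emph{Complex Dynamics}, Springer, New York,
1993.

\bibitem{CJ}
L. Carleson and P. W. Jones, \emph{On coefficient problems for univalent
functions and conformal dimension}, Duke Math. J. \textbf{66} (1992),
169--206.

\bibitem{EH}
A. Eremenko and W. Hayman, \emph{On the length of lemniscates}, Michigan Math.
J. \textbf{46} (1999), 409--415.

\bibitem{Falconer}
K. Falconer, \emph{Fractal Geometry}, 2nd ed., Wiley, Chichester, 2003.

\bibitem{GT}
D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations
of Second Order}, 2nd ed., Springer, Berlin, 1983.

\bibitem{GM}
I. Guill\'en-Mola, \emph{On the packing-dimension analogue of Bourgain's
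constant}, preprint, 2026, arXiv:2611.16945.

\bibitem{Hormander}
L. H\"ormander, \emph{An Introduction to Complex Analysis in Several
Variables}, 3rd ed., North-Holland, Amsterdam, 1990.

\bibitem{JW}
P. W. Jones and T. H. Wolff, \emph{Hausdorff dimension of harmonic measures in
the plane}, Acta Math. \textbf{161} (1988), 131--144.

\bibitem{Makarov99}
N. G. Makarov, \emph{Fine structure of harmonic measure}, St. Petersburg Math.
J. \textbf{10} (1999), 217--268.

\bibitem{OS}
J. Ortega-Cerd\`a and K. Seip, \emph{Harmonic measure and uniform densities},
Indiana Univ. Math. J. \textbf{53} (2004), 905--923.

\bibitem{Pom75}
Ch. Pommerenke, \emph{Univalent Functions}, Vandenhoeck \& Ruprecht,
G\"ottingen, 1975.

\bibitem{Pom92}
Ch. Pommerenke, \emph{Boundary Behaviour of Conformal Maps}, Springer, Berlin,
1992.

\end{thebibliography}

\end{document}
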